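\documentclass[english]{amsart}

\usepackage{amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\setlist[enumerate]{leftmargin=8mm,label=\rm{(\roman*)}}
\usepackage[colorlinks,linktocpage,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\ub}{\overline{u}}
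\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\init}{in}

\title[Non-equivariant real structures]{Non-equivariant real structures on symmetric spaces and affine $G$-varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the number of real forms of every complex symmetric space of a semisimple group, regarded as a variety without its group action: it is finite in dimension two and is the cardinality of the continuum in all other cases. More generally, a real affine variety with a smooth real point has continuum many real forms as soon as $\SU(2)$ acts on it neither trivially nor transitively. In particular, tori are the only affine homogeneous spaces of reductive groups of dimension at least four with finitely many real forms.
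\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Let $G$ be a complex simply-connected semisimple group and $\theta$ a non-trivial involution of $G$. The affine varieties $X=G/H$ with $G^\theta\subseteq H\subseteq N_G(G^\theta)$ are the \emph{symmetric spaces} of $G$. A \emph{real structure} on $X$ is an antiregular involution, and two real structures are \emph{equivalent} if they are conjugate by an automorphism of the variety $X$. The equivalence classes correspond to the \emph{real forms} of $X$, that is, to the isomorphism classes of real varieties whose complexification is isomorphic to $X$.

Moser-Jauslin and Terpereau \cite{MJT21} decided when $X$ carries a real structure that is equivariant for a given real structure on $G$, and showed that such structures then fall into $2^n$ classes for an explicit $n$. It remains to know whether these account for all the real forms of $X$, or at least whether finiteness persists when the group is forgotten. For the affine quadric surface, Blanc, Bot and Poloni \cite{BBP} found exactly four real forms. Their proof rests on a presentation of the full automorphism group, which is not available for the quadric threefold $\SL_2$. We settle the question for all symmetric spaces.

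\begin{theorem}\label{th:symmetric}
Let $X$ be a symmetric space.
\begin{enumerate}
\item If $\dim X=2$, then $X$ is the smooth affine quadric, with four real forms \emph{\cite{BBP}}, or the complement of a smooth conic in $\PP^2$, with two real forms.
\item If $\dim X\geq3$, then $X$ has exactly $2^{\aleph_0}$ real forms. For continuum many of them, the real locus is diffeomorphic to the compact symmetric space attached to $X$ and is a deformation retract of $X(\C)$.
\end{enumerate}
\end{theorem}

The second part comes from our main result, in which $X$ need not be homogeneous, rational, or normal. Write $S=\SL_2(\C)$, and let $\sigma_c\colon g\mapsto{}^t\overline g^{-1}$ be the real group structure with real locus $\SU(2)$. A real structure $\mu$ on an $S$-variety is \emph{$(S,\sigma_c)$-equivariant} if $\mu(g\cdot z)=\sigma_c(g)\cdot\mu(z)$ for all $g$ and $z$. The same terminology is used for other groups.

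\begin{theorem}\label{th:main}
Let $X$ be an affine $S$-variety with an $(S,\sigma_c)$-equivariant real structure $\mu$. Assume that the action is neither trivial nor transitive, and that $\mu$ fixes a smooth point. Then there are a cofinite subset $\HH$ of the upper half-plane and real structures $\mu_\Lambda$ on $X$, indexed by the non-empty finite subsets $\Lambda\subset\HH$, with the following properties.
\begin{enumerate}
\item\label{main:count} Fix $\lambda_0\in\HH$. An equivalence class of real structures contains $\mu_\Lambda$ for at most countably many $\Lambda\ni\lambda_0$. Consequently, $X$ has exactly $2^{\aleph_0}$ real forms.
\item\label{main:top} Each $\mu_\Lambda$ is conjugate to $\mu$ by a homeomorphism of $X(\C)$, which is a diffeomorphism if $X$ is smooth.
\item\label{main:rigid} The real variety $X/\mu_\Lambda$ has no non-trivial action of the additive group, and is not homogeneous under any real linear algebraic group.
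\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:main}
An affine variety $X$ has exactly $2^{\aleph_0}$ real forms in each of the following cases.
\begin{enumerate}
\item\label{cor:homog} $X$ is homogeneous under a connected reductive group, and is neither a torus nor the quotient of $\SL_2$ by a non-central subgroup.
\item\label{cor:simple} A simple group $G$ of rank at least two acts non-trivially on $X$ and, for some real group structure $\sigma$ on $G$, there is a $(G,\sigma)$-equivariant real structure on $X$ fixing a smooth point.
\end{enumerate}
\end{corollary}

\begin{remark}
Case \ref{cor:homog} includes all non-abelian connected reductive groups. It shows that an affine homogeneous space of a reductive group, of dimension different from three, has finitely many real forms if and only if it is a torus or a surface (see \S~\ref{subsec:homog}). We leave undecided the threefolds $\SL_2/\Pi$ with $\Pi$ finite and non-central; none of them is a symmetric space.

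Case \ref{cor:simple} includes, for such groups $G$, the cones over flag varieties and the closures of the non-zero adjoint orbits that meet a real form of the Lie algebra. Th.~\ref{th:main} also applies to linear actions, and hence to $\A^n$ for $n\geq3$, where the existence of a non-trivial real form is recorded as open in \cite{BBP}.
\end{remark}

\begin{remark}
Following Kulkarni \cite{Kul78} and Totaro \cite{Tot03}, a \emph{good complexification} of a closed manifold is a smooth real affine variety $U$ such that $U(\R)$ is diffeomorphic to that manifold and $U(\R)\to U(\C)$ is a homotopy equivalence. We obtain continuum many good complexifications, all isomorphic over $\C$, of every sphere $\Sph^n$ with $n\geq3$ and of every non-abelian compact connected Lie group.
\end{remark}

Here is how these statements compare with earlier work.
\begin{itemize}[leftmargin=4mm]
\item Equivariant real forms are finite in number for almost homogeneous varieties and for varieties of complexity one, by Lucchini Arteche and Terpereau \cite{LAT}. Cor.~\ref{cor:main} shows that equivariance is essential already for homogeneous spherical varieties.
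\item Dubouloz, Freudenburg and Moser-Jauslin \cite{DFMJ} found countably many real forms of the product of the affine quadric surface with $\A^2$. Bot \cite{Bot} constructed a rational affine surface with uncountably many, and Bot and Dubouloz \cite{BD} constructed quasi-projective surfaces with moduli of real forms. These results concern particular varieties, whereas Th.~\ref{th:main} is a criterion that can be applied to a given one.
\item Moser-Jauslin \cite{MJ} found families of real circle actions that become linear on $\A^4$ over $\C$. They are distinguished up to equivariant isomorphism. Here we have to exclude arbitrary isomorphisms.
\end{itemize}

To construct $\mu_\Lambda$, we reglue $X$ along complex conjugate fibers of an invariant function. The gluing maps are shears with a pole, modeled on Nagata's automorphism \cite{Nag72}. To distinguish the resulting real forms, we filter their coordinate rings by the filtration that defines Popov's contraction \cite{Pop86}. The reglued fibers become multiple in the graded ring, and we deduce that this ring has no non-zero real homogeneous locally nilpotent derivation. This forces every real isomorphism to preserve the filtration, and hence the reglued fibers. Passing to leading terms of derivations is a method of Makar-Limanov \cite{ML96}. Combining it with a count of roots of Mason--Stothers type is a standard way to prove rigidity; see \cite{Fre17}.

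In \S~\ref{sec:background} we gather the facts we need on derivations and on $S$-actions. The real structures $\mu_\Lambda$ are defined in \S~\ref{sec:existence}, and their graded rings are studied in \S~\ref{sec:graded}. In \S~\ref{sec:number} we count the equivalence classes and prove the results above.

\bigskip

\noindent\textbf{Convention.}
Varieties are integral, and algebras and derivations are over $\C$. We write $\Gamma=\Gal(\C/\R)$. A real structure on an affine variety amounts to an antilinear involution $\kappa\colon f\mapsto\overline f$ of its coordinate ring. A function is \emph{real} if it is fixed by $\kappa$, and a map is \emph{real} if it commutes with $\kappa$. \textbf{Up to the end of \S~\ref{subsec:invariant}, the pair $(X,\mu)$ is as in Th.~\ref{th:main}.} We put $A=\C[X]$, $A_0=A^S$ and $B=\Spec A_0$, and we write $\m_b\subset A_0$ for the ideal of a closed point $b\in B$.

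\section{General background on derivations and $\SL_2$-actions}\label{sec:background}

\subsection{Degree functions and derivations}\label{subsec:derivations}
We use the following standard facts on a non-zero locally nilpotent derivation $\delta$ of a domain $R$; see \cite[Chp.~1]{Fre17}.
\begin{itemize}[leftmargin=4mm]
\item If a non-zero product lies in $\ker\delta$, then so do its factors. In particular, $\delta$ kills the units.
\item If $L$ is the fraction field of $\ker\delta$, then $R$ embeds birationally in a polynomial ring $L[t]$ in such a way that $\delta=d/dt$.
\item If $\delta$ extends to a derivation of a domain integral over $R$, then the extension is locally nilpotent (Vasconcelos \cite{Vas69}).
\end{itemize}
By the first fact, if $R$ is finitely generated and $\delta$ is a locally nilpotent derivation of $R[1/f]$, then $f^n\delta$ is a locally nilpotent derivation of $R$ for $n\gg0$.

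A \emph{degree function} on a domain $R$ is a map $\deg\colon R\setminus\{0\}\to\Z$ whose opposite is a valuation trivial on $\C^*$. We set $\deg0=-\infty$. The associated graded ring $\gr R$ is a domain, and $\init(f)\in\gr R$ denotes the leading form of $f$. The degree function extends to localizations, and $\gr(R[1/f])=(\gr R)[1/\init(f)]$.

\begin{lemma}\label{lem:leading}
Let $\deg$ be a non-negative degree function on $R$ such that $\gr R$ is finitely generated. Let $\xi$ be a non-zero derivation of a localization $R[1/f]$. Then
\[d(\xi)=\sup_{g\neq0}\,(\deg\xi(g)-\deg g)\]
is finite, and $\xi$ induces a non-zero derivation $\gr\xi$ of $\gr(R[1/f])$, homogeneous of degree $d(\xi)$. It is locally nilpotent if $\xi$ is locally nilpotent, or if $\xi$ is locally finite and $d(\xi)>0$.
\end{lemma}

\begin{proof}
Choose finitely many $g_i\in R$ whose leading forms generate $\gr R$. Every $g\in R$ is a linear combination of monomials in the $g_i$ of degree at most $\deg g$. By the product and quotient rules, the supremum is therefore attained at some $g_i$. If $(\gr\xi)^n(\init(g))\neq0$, then $\xi^n(g)$ is non-zero of degree $\deg g+n\,d(\xi)$. Under either hypothesis this fails for $n\gg0$, because $\deg$ is bounded above on a finite-dimensional space.
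\end{proof}

\subsection{Covariants}\label{subsec:covariants}
Let $V$ be the standard $S$-module, with a basis $v_1,v_2$ such that $\det(v_1,v_2)=1$. Put $M_n=\Hom_S(\Sym^nV,A)$. With the product defined by $(FF')(v^{n+m})=F(v^n)F'(v^m)$, the sum $M=\bigoplus_nM_n$ is the algebra $\C[X\times V]^S$. Thus it is a finitely generated domain with $M_0=A_0$. Evaluation gives the isotypic decomposition
\[A=\bigoplus_{n\geq0}M_n\otimes\Sym^nV.\]
The involution $\kappa$ commutes with $\SU(2)$, so it preserves each summand.

For $F\in M_n$ and $F'\in M_m$, the Clebsch--Gordan decomposition yields covariants $F_j\in M_{n+m-2j}$ such that
\begin{equation}\label{eq:CG}
F(w)F'(w')=(FF')(ww')+\sum_{j\geq1}F_j(\omega_j(w,w')).
\end{equation}
Here $w$ and $w'$ are products of $n$ and $m$ vectors. The contraction $\omega_j(w,w')$ is a sum over all choices of $j$ disjoint pairs, each made of a factor of $w$ and a factor of $w'$. The corresponding term is the product of the determinants of these pairs and of the remaining vectors. By multilinearity, \eqref{eq:CG} also holds for vectors with coordinates in a localization of $A$.

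For $f\in A\setminus\{0\}$, let $\deg f$ be the largest $n$ such that $f$ has a non-zero component in $M_n\otimes\Sym^nV$. By \eqref{eq:CG}, this is a degree function, and
\[\gr A=\bigoplus_nM_n\otimes\C[x,y]_n\subset M[x,y],\qquad\init\bigl(F(v_1^iv_2^j)\bigr)=Fx^iy^j.\]
This finitely generated domain is the contraction of \cite{Pop86}.

Let $e\in\mathfrak{sl}_2$ be given by $ev_1=0$ and $ev_2=v_1$. It acts on $A$ as a locally nilpotent derivation. If $t$ is an element killed by $e$, in $A$ or in a localization of $A$ at invariants, then
\begin{equation}\label{eq:shear}
\exp(te)\bigl(F(v_1^iv_2^j)\bigr)=F\bigl(v_1^i(v_2+tv_1)^j\bigr).
\end{equation}

\subsection{General orbits and anisotropic cones}
Put $Q_m=\C[z_1,\dots,z_m]/(\sum z_i^2)$, with the real structure that fixes the $z_i$.

\begin{definition}
A \emph{model cone} is a graded algebra with real structure $Q_m^\Pi$ of one of the following two kinds:
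\begin{itemize}[leftmargin=4mm]
\item $m=3$, $\deg z_i=2$, and $\Pi\subseteq\{\pm1\}$ acts by scalars;
\item $m=4$, $\deg z_i=1$, and $\Pi$ is a finite group of unit quaternions acting on $\R^4$ by right multiplication.
\end{itemize}
\end{definition}

In both cases no non-trivial element of $\Pi$ has the eigenvalue $1$, so $\Pi$ acts freely on $\Spec Q_m\setminus\{0\}$.

\begin{lemma}\label{lem:fibers}
We have $A_0\neq\C$. The real points $b\in B$ such that $\gr A/\m_b\gr A$ is isomorphic to a model cone are Zariski dense in $B$.
\end{lemma}

\begin{proof}
The real points of $X$ are Zariski dense, since one of them is smooth. Embed $X$, compatibly with $S$ and $\mu$, as a closed subvariety of the complexification of a Euclidean representation of $\SU(2)$. A real point $z$ satisfies $\langle\xi z,z\rangle=0$ for all $\xi\in\mathfrak{su}(2)$, and hence for all $\xi\in\mathfrak{sl}_2$. By the Kempf--Ness criterion \cite{KN79}, the orbit $Sz$ is closed. If it has maximal dimension, it is the whole fiber of $X\to B$ through $z$, because any other orbit in that fiber would contain it in its closure. As the action is not transitive, $B$ is not a point.

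In characteristic zero the general fibers of $X\to B$ are reduced. So, for all real $z$ in a dense open subset of $X$, we have $\dim Sz>0$ and $A/\m_bA=\C[Sz]$, where $b$ is the image of $z$. Restriction embeds this algebra in the continuous functions on $\SU(2)z$. Its image is dense by the Stone--Weierstrass theorem. Since multiplicities are finite, the image consists of all the $\SU(2)$-finite functions.

A proper closed subgroup of $\SU(2)$ is finite, a circle, or the normalizer of a circle. Hence $\SU(2)z\simeq\Sph^{m-1}/\Pi$ with $(m,\Pi)$ as in the definition. The spherical harmonics of degree $j$ are isotypic of type $\Sym^{2j}V$ on $\Sph^2$, and of type $\Sym^jV$ on $\Sph^3$. Therefore the isotypic filtration of $A/\m_bA$ has graded ring $Q_m^\Pi$. This ring equals $\gr A/\m_b\gr A$, since the isotypic components of $A$ are $A_0$-modules.
\end{proof}

\begin{proposition}\label{prop:cones}
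Let $Q$ be a model cone.
\begin{enumerate}
\item\label{cones:rigid} $Q$ has no non-zero real homogeneous locally nilpotent derivation.
\item\label{cones:action} Let $S$ act on $Q$ by graded automorphisms, with no non-zero invariant of positive degree. Then the part of degree $n$ of $Q$ is a sum of copies of $\Sym^nV$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $Q=Q_m^\Pi$. The map $\Spec Q_m\to\Spec Q$ is \'etale outside the vertex, and $Q_m$ is normal of dimension at least two. Thus every derivation of $Q$ extends uniquely to $Q_m$. By uniqueness, the extension commutes with $\Pi$ and is compatible with brackets, with the grading and with $\kappa$. It preserves local nilpotency by \S~\ref{subsec:derivations}.

\ref{cones:rigid}: We may assume that $Q=Q_m$. Let $Y\subset\PP^{m-1}$ be the projective quadric, which has no real point. Suppose that $\delta$ is a derivation as in the statement. Let $d\geq1$ be the largest integer such that the elements $\eta_i=\delta^d(z_i)$ are not all zero. They are real, homogeneous of the same degree, and lie in $\ker\delta$. They define a real rational map $\eta=(\eta_1:\dots:\eta_m)$ from $Y$ to $Y$, namely
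\[\eta([z])=\lim_{t\to\infty}[\exp(t\delta)\cdot z].\]
This map is not constant, since its value would be a real point. So the $\eta_i$ have positive degree, and the algebra they generate has transcendence degree $\dim\eta(Y)+1$. As $\ker\delta$ has transcendence degree $m-2$, we must have $m=4$, and the closure $C$ of $\eta(Y)$ is an irreducible curve on $Y\simeq\PP^1\times\PP^1$. It is stable under conjugation and has no real point, so it is not a line.

Each $\eta_i$ vanishes on $C$, as one sees from the top coefficient in $t$ of the identity $\eta_i(\exp(t\delta)\cdot z)=\eta_i(z)$. Two of the $\eta_i$ are linearly independent, so they have different divisors in the same class. Hence there is a non-zero $f$ among the $\eta_i$ whose divisor is $jC+C'$, with $C'$ effective, non-zero, and not containing $C$.

For general $z$, let $O_z\subset Y$ be the closure of the set of points $[\exp(t\delta)\cdot z]$. The function $f$ is a non-zero constant along the orbit of $z$. So $O_z$ is a curve that meets $\{f=0\}$ only at $\eta([z])$, and this point does not lie on $C'$. Disjoint curves on $\PP^1\times\PP^1$ are unions of lines of the same ruling. Thus we may assume that $C'$ has class $(l,0)$ with $l\geq1$, and that $O_z$ is the line of class $(1,0)$ through $[z]$. This general line meets $C$ in a single point, so $C$ has class $(i,1)$, and $i\geq1$ because $C$ is not a line. Then the divisor of $f$ has class $(ij+l,j)$ with $ij+l>j$. This is impossible, as it is a multiple of the hyperplane class $(1,1)$.

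\ref{cones:action}: The action of $\mathfrak{sl}_2$ extends to $Q_m$. It preserves the span $W$ of the $z_i$ and fixes the quadratic relation. The module $W$ has no non-zero invariant vector, since the product of the $\Pi$-translates of such a vector would be an invariant of positive degree in $Q$. Also, $\Sym^3V$ has no invariant quadratic form. Therefore $W\simeq\Sym^2V$ if $m=3$, and the relation is the discriminant, while $W\simeq V\otimes\C^2$ if $m=4$, and the relation is the determinant. The forms of degree $j$ in the $z_i$ then make up $\Sym^{2j}V$ and $\Sym^jV\otimes\C^{j+1}$ respectively.
\end{proof}

\section{Existence of twisted real structures}\label{sec:existence}

\begin{notation}\label{not:choices}
We make the following choices once and for all.
\begin{itemize}[leftmargin=4mm]
\item Let $s\in A_0$ be the product of a finite family of non-zero real generators of $A_0$. Repeating a generator if necessary, we may assume by Lem.~\ref{lem:fibers} that $s$ is not constant.
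\item Let $\beta\in M_k$ be non-zero, with $k\geq1$. It exists because the action is non-trivial. Put $\partial=\beta(v_1^k)^2e$ and $\overline\partial=\kappa\partial\kappa$. These are $A_0$-linear locally nilpotent derivations of $A$.
\item The map $\exp(-t\overline\partial)\,\partial\exp(t\overline\partial)$ is a derivation from $A$ to the polynomial ring $A[t]$. Since $A$ is finitely generated, we can choose $N\geq0$ such that all its values have degree at most $2N$ in $t$.
\item Let $B^\circ\subseteq B$ be a dense open subset such that, for $b\in B^\circ$, the ring $\gr A/\m_b\gr A$ is reduced and $\beta\notin\m_bM_k$. It exists because $\gr A$ is a finitely generated domain of characteristic zero and $M_k$ is a finitely generated torsion-free $A_0$-module.
\end{itemize}
Let $\HH$ be the set of $\lambda\in\C$ with positive imaginary part such that
\begin{enumerate}[(a)]
\item\label{adm:a} $s-\lambda$ is not a zero divisor on $M/\beta M$; and
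\item\label{adm:b} the fiber $s^{-1}(\lambda)\subset B$ is non-empty, and $B^\circ$ meets it in a dense subset.
\end{enumerate}
These conditions exclude only finitely many $\lambda$. Indeed, each associated prime of $M/\beta M$ contains at most one of the $s-\lambda$. Likewise, the components of the fibers of $s$ are divisors, and only finitely many prime divisors miss $B^\circ$.
\end{notation}

Let $\Lambda\subset\HH$ be finite and non-empty, and put
\[u=\prod_{\lambda\in\Lambda}(s-\lambda),\qquad h=u\ub,\qquad c=\ub^{2N}/u.\]
The elements $u$ and $\ub$ generate the unit ideal of $\C[s]$. Consider the automorphisms
\[\varphi=\exp(c\,\partial)\in\Aut(A[1/u]),\qquad\overline\varphi=\kappa\varphi\kappa=\exp(\overline c\,\overline\partial)\in\Aut(A[1/\ub]).\]
Both extend to $A[1/h]$ and fix $A_0[1/h]$ pointwise. We set
\[\psi=\varphi\,\overline\varphi\in\Aut(A[1/h]),\qquad A_\Lambda=\psi(A)\subset A[1/h].\]

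\begin{proposition}\label{prop:gluing}
The automorphism $\overline\varphi^{-1}\varphi\,\overline\varphi$ restricts to an automorphism of $A[1/u]$. We have
\[A_\Lambda[1/\ub]=\varphi(A[1/\ub]),\qquad A_\Lambda[1/u]=\overline\varphi(A[1/u]),\]
and $A_\Lambda$ is stable under $\kappa$.
\end{proposition}

\begin{proof}
The automorphism $\overline\varphi^{-1}\varphi\,\overline\varphi$ is the exponential of the locally nilpotent derivation $c\exp(-\overline c\,\overline\partial)\,\partial\exp(\overline c\,\overline\partial)$. This derivation kills $u$ and maps $A$ into $\sum_{j=0}^{2N}c\,\overline c^{\,j}A\subseteq A[1/u]$. The first assertion follows.

The first equality holds because $\overline\varphi$ preserves $A[1/\ub]$. The second follows from $\psi=\overline\varphi\,(\overline\varphi^{-1}\varphi\,\overline\varphi)$. These two rings are exchanged by $\kappa$, and their intersection is $A_\Lambda$ because $u$ and $\ub$ generate the unit ideal.
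\end{proof}

\begin{definition}
We denote by $\mu_\Lambda$ the real structure on $X$ given by the antilinear involution $\psi^{-1}\kappa\psi$ of $A$. Thus $X/\mu_\Lambda\simeq\Spec A_\Lambda^\kappa$.
\end{definition}

\begin{example}\label{ex:SL2}
Let $S$ act by conjugation on
\[X=\SL_2\simeq\{\zeta_+\zeta_-+\zeta_0^2+s^2=1\},\]
where $s$ is half the trace, and let $\mu=\sigma_c$. In suitable coordinates, $\kappa$ fixes $s$ and $\zeta_0$ and exchanges $\zeta_+$ and $\zeta_-$. We have $A_0=\C[s]$ and $M=\C[s,\beta]$ with $\beta(v_1^2)=\zeta_+$. Up to a scalar,
\[\partial=\zeta_+^2\Bigl(\zeta_+\frac{\partial}{\partial\zeta_0}-2\zeta_0\frac{\partial}{\partial\zeta_-}\Bigr).\]
We may take $B^\circ=B=\A^1$, and then $\HH$ is the whole upper half-plane. The real form $X/\mu_\Lambda$ is the $3$-sphere, reglued along the conjugacy classes on which $s\in\Lambda\cup\overline\Lambda$.
\end{example}

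\begin{proof}[Proof of Th.~\ref{th:main}\,\ref{main:top}]
Let $\Phi$ be the flow of $\partial$ for the time $c$, and put $\overline\Phi=\mu\Phi\mu$. These maps preserve $s$ and induce $\varphi$ and $\overline\varphi$ on functions. On $\{h\neq0\}$ we have $\mu_\Lambda=\Psi\mu\Psi^{-1}$, where $\Psi=\overline\Phi\,\Phi$.

Choose a smooth function $\chi\colon\C\to[0,1]$, supported in the upper half-plane and equal to $1$ near $\Lambda$. Let $\Phi_\chi$ be the flow of $\partial$ for the time $\chi(s)c$. The maps $\Phi_\chi$ and $\mu\Phi_\chi\mu$ have disjoint supports, so their product $\Psi_\chi$ commutes with $\mu$. Hence $\Theta=\Psi\Psi_\chi^{-1}$ conjugates $\mu$ into $\mu_\Lambda$ on $\{h\neq0\}$.

Where $s$ is close to $\Lambda$, we have $\Theta=\overline\Phi$, which is an automorphism of $\{\ub\neq0\}$. Where $s$ is close to $\overline\Lambda$, we have $\Theta=\overline\Phi\,\Phi\,\overline\Phi^{-1}$, which is an automorphism of $\{u\neq0\}$ by Prop.~\ref{prop:gluing}. All these maps preserve $s$. So $\Theta$ extends to a homeomorphism of $X(\C)$, which is a diffeomorphism if $X$ is smooth, and $\mu_\Lambda=\Theta\mu\Theta^{-1}$ everywhere by continuity.
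\end{proof}

\section{The graded ring of a twisted real form}\label{sec:graded}

The degree function of \S~\ref{subsec:covariants} extends to $A[1/h]$. Its restriction to $A_\Lambda$ is non-negative and $\kappa$-invariant. We put $D_\Lambda=\gr A_\Lambda$. Then $D_\Lambda[1/h]=(\gr A)[1/h]$. The part of degree zero of $D_\Lambda$ is $A_\Lambda\cap A_0[1/h]$, which equals $A_0$ because $\psi$ fixes $A_0[1/h]$ pointwise. We now describe $D_\Lambda$ near $\{u=0\}$.

\begin{notation}
Put $M'=M[1/\ub]$, $\beta'=\ub^N\beta$, $\alpha=\beta'^2\in M'_{2k}$ and $a=\alpha(v_1^{2k})$. Thus $\varphi=\exp((a/u)e)$. In the polynomial ring $P=M'[x_1,x_2,x_3]$, let $P^0$ be the subalgebra spanned by the monomials
\[Fx_1^ix_2^lx_3^j\quad\text{with }F\in M'_{i+l+j}.\]
It is the ring of invariants of the action of $\C^*$ on $P$ that has character $n$ on $M'_n$ and character $-1$ on the variables. In particular, it is finitely generated. We give $P$ a second grading, called the \emph{weight}, in which $M'$ has weight $0$ and $x_1,x_2,x_3$ have weights $1,1,2k+1$. The element
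\[r=ux_3-\alpha x_1^{2k+1}\]
is homogeneous for both gradings.
\end{notation}

\begin{proposition}\label{prop:graded}
The homomorphism of $M'$-algebras
\[\ell\colon P\to M[1/h][x,y],\qquad x_1\mapsto x,\quad x_2\mapsto uy,\quad x_3\mapsto\alpha x^{2k+1}/u\]
has kernel $rP$, and $\ell(P^0)=D_\Lambda[1/\ub]$. The algebra $D_\Lambda$ is finitely generated.
\end{proposition}

\begin{proof}
By condition \ref{adm:a}, the element $u$ is not a zero divisor modulo $\beta'$, and hence not modulo $\alpha$. As $M'$ is a domain, it follows that $\alpha$ is not a zero divisor modulo $u$. If $uf=rg$ in $P$, reduction modulo $u$ then shows that $u$ divides $g$, so $r$ divides $f$. Thus $P/rP$ has no $u$-torsion. Since $\ell$ induces an isomorphism $(P/rP)[1/u]\simeq M[1/h][x,y]$, we get $\ker\ell=rP$.

Introduce the vectors
\[w_1=v_1,\qquad w_2=uv_2,\qquad w_3=v_2+(a/u)v_1,\]
which satisfy $uw_3=w_2+aw_1$. Define a linear map $\Sigma\colon P^0\to A[1/h]$ by
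\[\Sigma(Fx_1^ix_2^lx_3^j)=F(w_1^iw_2^lw_3^j).\]
By \eqref{eq:shear} and Prop.~\ref{prop:gluing}, the images of the monomials with $l=0$ span $A_\Lambda[1/\ub]$. This ring contains $u$ and $a=\varphi(a)$, and $w_2=uw_3-aw_1$, so it contains the other images as well. Hence $\Sigma(P^0)=A_\Lambda[1/\ub]$. Expanding $w_3^j$ shows that, if $g\in P^0$ is homogeneous of weight $n$, then $\deg\Sigma(g)\leq n$ and the class of $\Sigma(g)$ in degree $n$ is $\ell(g)$. Therefore $\ell(P^0)\subseteq D_\Lambda[1/\ub]$.

We claim that if moreover $\ell(g)=0$, then $\Sigma(g)$ is the image of a sum of monomials of weight less than $n$. It suffices to treat $g=r\cdot Fx_1^ix_2^lx_3^j$ with $F\in M'_{i+l+j+1}$. In this case
\begin{align*}
\Sigma(g)&=uF(w_1^iw_2^lw_3^{j+1})-(\alpha F)(w_1^{2k+i+1}w_2^lw_3^j)\\
&=F(w_1^iw_2^{l+1}w_3^j)+\Bigl[\alpha(w_1^{2k})F(w_1^{i+1}w_2^lw_3^j)-(\alpha F)(w_1^{2k+i+1}w_2^lw_3^j)\Bigr].
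\end{align*}
The first term is the image of a monomial of weight $n-2k$. Apply \eqref{eq:CG} to the bracket. The only determinants that occur are $\det(w_1,w_1)=0$, $\det(w_1,w_2)=u$ and $\det(w_1,w_3)=1$, all of which lie in $A_0$. So the bracket is the image of a sum of monomials that involve only proper divisors of $x_1^{2k+i+1}x_2^lx_3^j$. These have weight less than $n$, and the claim is proved.

Now write a non-zero $f\in A_\Lambda[1/\ub]$ as $\Sigma(g)$, with the highest weight $n$ in $g$ as small as possible. By the claim, the component $g_n$ of weight $n$ satisfies $\ell(g_n)\neq0$. Hence $\init(f)=\ell(g_n)$, and $\ell(P^0)=D_\Lambda[1/\ub]$.

Thus $D_\Lambda[1/\ub]$ is finitely generated, and so is its conjugate $D_\Lambda[1/u]$. Finite generation is local for the Zariski topology, so $D_\Lambda$ is finitely generated.
\end{proof}

The next lemma expresses that the reglued fibers have become multiple.

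\begin{lemma}\label{lem:multiple}
\leavevmode
\begin{enumerate}
\item\label{mult:fiber} If $b\in B^\circ$ and $u(b)=0$, then $D_\Lambda/\m_bD_\Lambda$ is not reduced.
\item\label{mult:der} For every derivation $\delta$ of $D_\Lambda$, the element $\delta(s)$ is nilpotent modulo $u$ and modulo $\ub$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $E=D_\Lambda[1/\ub]$, so that $E/uE=D_\Lambda/uD_\Lambda$. By Prop.~\ref{prop:graded}, $E$ is the ring of $\C^*$-invariants of $\widetilde E=P/rP$. The element $q=\beta'x_1^k$ of $E$ satisfies
\begin{equation}\label{eq:q}
q^3=u\cdot(\beta'x_1^{k-1}x_3)\in uE.
\end{equation}

\ref{mult:fiber}: Since $x_3$ has weight $2k+1$, the part of degree $k$ of $E$ is $\bigoplus_{i+l=k}M'_kx_1^ix_2^l$. As $\beta\notin\m_bM_k$ and $\ub(b)\neq0$, the class of $q$ in $E/\m_bE$ is non-zero. It is nilpotent by \eqref{eq:q}.

\ref{mult:der}: Let $\p$ be a minimal prime over $uE$. The ring $E/uE$ is a subring of
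\[\widetilde E/u\widetilde E=(M'/uM')[x_1,x_2,x_3]/(\alpha x_1^{2k+1}),\]
so $\p=\mathfrak P\cap E$ for some minimal prime $\mathfrak P$ over $u\widetilde E$. The variable $x_3$ is not a zero divisor in the displayed ring, and hence $x_3\notin\mathfrak P$.

Suppose that $\mathfrak P$ contains $M'_n$ for all $n\geq1$. Then $\p$ contains the ideal of $E$ spanned by the homogeneous elements of positive degree. This is a non-zero prime not containing $u$. So $\p$ has height at least two, which contradicts Krull's principal ideal theorem. Hence there are $n\geq1$ and $F\in M'_n$ such that the element $g=Fx_3^n$ of $E$ does not lie in $\p$. In $E$ we have
\[ug=q^2\cdot(Fx_1x_3^{n-1}).\]
Both $u$ and $q$ lie in $\p$, by \eqref{eq:q}. Extending $\delta$ to $E$ and applying it to this identity, we get $g\,\delta(u)\in\p$, and so $\delta(u)\in\p$. As $u$ is a polynomial in $s$ with simple roots, $\delta(s)\in\p$.

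This holds for all $\p$, so $\delta(s)$ is nilpotent modulo $u$. The same result for $\kappa\delta\kappa$ gives the assertion for $\ub$.
\end{proof}

\begin{proposition}\label{prop:rigid}
\leavevmode
\begin{enumerate}
\item\label{rigid:vertical} Every locally nilpotent derivation of $D_\Lambda$ kills $A_0$.
\item\label{rigid:real} $D_\Lambda$ has no non-zero real homogeneous locally nilpotent derivation.
\item\label{rigid:finite} Let $f\in A_\Lambda$ be real and non-zero. Every real locally finite derivation $\xi$ of $A_\Lambda[1/f]$ satisfies $\deg\xi(g)\leq\deg g$ for all $g$.
\end{enumerate}
\end{proposition}

\begin{proof}
\ref{rigid:vertical}: Let $\delta\neq0$ be locally nilpotent, and embed $D_\Lambda$ in $L[t]$ with $\delta=d/dt$. Suppose that $s$ has degree $n\geq1$ in $t$, and choose $\lambda\in\Lambda$. By Lem.~\ref{lem:multiple}\,\ref{mult:der}, every root of $s-\lambda$ or of $s-\overline\lambda$ in an algebraic closure of $L$ is multiple. Each of these two coprime polynomials therefore has a common factor of degree at least $n/2$ with $ds/dt$. This is impossible, since $ds/dt$ has degree $n-1$. Hence $\delta(s)=0$. Then $\delta$ kills the factors of $s$, and these generate $A_0$.

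\ref{rigid:real}: Let $\delta$ be such a derivation. It is $A_0$-linear by \ref{rigid:vertical}, so it extends to a locally nilpotent derivation of $(\gr A)[1/h]$. Choose a homogeneous $g$ with $\delta(g)\neq0$. The graded pieces are finitely generated torsion-free $A_0[1/h]$-modules, so $\delta(g)$ is non-zero modulo $\m_b$ for all $b$ in a dense open subset of $\{h\neq0\}$. By Lem.~\ref{lem:fibers}, $\delta$ induces a non-zero real homogeneous locally nilpotent derivation of a model cone. This contradicts Prop.~\ref{prop:cones}\,\ref{cones:rigid}.

\ref{rigid:finite}: Otherwise $d(\xi)>0$. By Lem.~\ref{lem:leading}, $\gr\xi$ is then a non-zero real homogeneous locally nilpotent derivation of $D_\Lambda[1/\init(f)]$. Multiplying it by a large power of $\init(f)$ contradicts \ref{rigid:real}.
\end{proof}

\section{Number of equivalence classes}\label{sec:number}

\subsection{An invariant of the twisted real forms}\label{subsec:invariant}
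The real structures $\mu_\Lambda$ and $\mu_{\Lambda'}$ are equivalent if and only if there is a real isomorphism between $A_\Lambda$ and $A_{\Lambda'}$.

\begin{theorem}\label{th:filtration}
Every real isomorphism $A_{\Lambda'}\simeq A_\Lambda$ preserves the degree functions.
\end{theorem}

\begin{proof}
Use the isomorphism to transport the data attached to $\Lambda'$ to the ring $R=A_\Lambda$. We get a second degree function $\deg'$ on $R$, its subalgebra $A_0'\simeq A_0$ of elements of degree at most zero, and a real element $h'\in A_0'$. Since $\psi$ is an automorphism of $A[1/h]$, and likewise for $\Lambda'$, we also get an action of $S$ on $R[1/h']$. Its invariants are $A_0'[1/h']$, its isotypic decomposition defines $\deg'$, and $\mathfrak{su}(2)$ acts by real locally finite derivations. In this proof $S$ acts only through this second action, while $\gr$ always refers to the first degree function.

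By Prop.~\ref{prop:rigid}\,\ref{rigid:finite}, the Lie algebra $\mathfrak{su}(2)$ preserves the filtration of $R[1/h']$ by $\deg$. Hence so does $S$, and $S$ acts on $\gr(R[1/h'])=D_\Lambda[1/\init(h')]$. Complete reducibility gives
\begin{equation}\label{eq:invariants}
D_\Lambda[1/\init(h')]^S=\gr(A_0'[1/h']).
\end{equation}
A nilpotent element of $\mathfrak{sl}_2$ acts on $D_\Lambda[1/\init(h')]$ as a locally nilpotent derivation. After multiplication by a power of $\init(h')$ it becomes one of $D_\Lambda$, so it kills $A_0$ by Prop.~\ref{prop:rigid}\,\ref{rigid:vertical}. Nilpotent elements span $\mathfrak{sl}_2$, and therefore the algebra \eqref{eq:invariants} contains $A_0$.

On the other hand, elements with algebraically independent leading forms are algebraically independent. So the algebra \eqref{eq:invariants} has transcendence degree at most that of $A_0'$, which equals that of $A_0$. A homogeneous element of positive degree would be transcendental over $A_0$. Hence $\deg$ vanishes on $A_0'\setminus\{0\}$, that is, $A_0'\subseteq A_0$. By symmetry, $A_0'=A_0$.

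It follows that $S$ acts $A_0$-linearly on the graded ring $D_\Lambda[1/hh']=(\gr A)[1/hh']$, with no non-zero invariant of positive degree. By Lem.~\ref{lem:fibers}, we can choose $b\in B$ with $(hh')(b)\neq0$ such that the fiber of this ring at $b$ is a model cone. The induced action on this fiber has no non-zero invariant of positive degree either, so Prop.~\ref{prop:cones}\,\ref{cones:action} applies to it.

Consider an isotypic component of the part of degree $n$ of $D_\Lambda[1/hh']$, of type other than $\Sym^nV$. It is a finitely generated torsion-free $A_0[1/hh']$-module whose fiber at $b$ is zero. By Nakayama's lemma, it is zero. Consequently, the elements of $R[1/hh']$ with $\deg\leq n$ form the sum of the isotypic components of types $\Sym^jV$ with $j\leq n$. This says that $\deg=\deg'$.
\end{proof}

\begin{definition}
Let $Z_\Lambda\subseteq B$ be the closure of the set of closed points $b$ such that $D_\Lambda/\m_bD_\Lambda$ is not reduced. Put $B_\Lambda=B\setminus Z_\Lambda$.
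\end{definition}

\begin{corollary}\label{cor:invariant}
We have $B^\circ\cap\{h\neq0\}\subseteq B_\Lambda\subseteq\{h\neq0\}$. If $\mu_\Lambda$ and $\mu_{\Lambda'}$ are equivalent, then the varieties $B_\Lambda$ and $B_{\Lambda'}$ are isomorphic by a real automorphism of $B$.
\end{corollary}

\begin{proof}
The first inclusion follows from $D_\Lambda[1/h]=(\gr A)[1/h]$ and the choice of $B^\circ$. By Lem.~\ref{lem:multiple}\,\ref{mult:fiber} and condition \ref{adm:b} of Notation~\ref{not:choices}, the set $Z_\Lambda$ contains $\{u=0\}$. It is stable under conjugation, so it contains $\{h=0\}$. Finally, an equivalence induces a real isomorphism of graded algebras $D_{\Lambda'}\simeq D_\Lambda$ by Th.~\ref{th:filtration}. Its part of degree zero is the required automorphism.
\end{proof}

\begin{example}
In Example~\ref{ex:SL2} we have $B_\Lambda=\A^1\setminus(\Lambda\cup\overline\Lambda)$. So if $\mu_\Lambda$ and $\mu_{\Lambda'}$ are equivalent, a real affine transformation maps $\Lambda\cup\overline\Lambda$ onto $\Lambda'\cup\overline{\Lambda'}$. For instance, the sets $\{i,ti\}$ with $t>1$ give pairwise non-isomorphic real forms of $\SL_2$, each with real locus $\Sph^3$.
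\end{example}

\begin{proof}[Proof of Th.~\ref{th:main}\,\ref{main:count} and \ref{main:rigid}]
For a complex variety $Y$, consider the non-constant regular functions $f$ on $Y$ that omit the values $0$ and $1$. Such an $f$ is determined by the classes of $f$ and $1-f$ in $\mathcal O(Y)^*/\C^*$, because an identity $c_1f+c_2(1-f)=1$ with constant $c_1,c_2$ forces $c_1=c_2=1$. By Rosenlicht's unit theorem, the group $\mathcal O(Y)^*/\C^*$ is finitely generated. Hence there are at most countably many such $f$, and each omits only finitely many values. The set $\Omega(Y)\subset\C$ of values omitted by at least one of them is therefore countable. It depends only on the isomorphism class of $Y$.

By Cor.~\ref{cor:invariant}, the set $\Omega(B_\Lambda)$ depends only on the equivalence class of $\mu_\Lambda$. If $\lambda_0\in\Lambda$, the function $f=(s-\lambda_0)/(\overline{\lambda_0}-\lambda_0)$ on $B_\Lambda$ shows that
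\[\Lambda\subseteq\lambda_0+(\overline{\lambda_0}-\lambda_0)\,\Omega(B_\Lambda).\]
Thus only countably many $\Lambda\ni\lambda_0$ give a prescribed class, and there are at least $2^{\aleph_0}$ classes. There cannot be more, since a real structure is determined by its effect on finitely many generators of $A$. This proves \ref{main:count}.

A non-trivial action of the additive group on $X/\mu_\Lambda$ would give a non-zero real locally nilpotent derivation of $A_\Lambda$. This is excluded by Lem.~\ref{lem:leading} and Prop.~\ref{prop:rigid}\,\ref{rigid:real}. If a connected real linear algebraic group acts on $X/\mu_\Lambda$, it preserves the filtration by Prop.~\ref{prop:rigid}\,\ref{rigid:finite}. Its complexification therefore acts on $B$, compatibly with the surjection $X\to B$, and preserves $Z_\Lambda$. As $Z_\Lambda$ is non-empty and different from $B$, the action is not transitive. Since $X$ is connected, this proves \ref{main:rigid}.
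\end{proof}

\subsection{Homogeneous spaces and simple groups}\label{subsec:homog}

\begin{proof}[Proof of Cor.~\ref{cor:main}]
\ref{cor:homog}: Write $X=G/H$. The group $H$ is reductive by Matsushima's criterion. Choose maximal compact subgroups $K_H\subseteq H$ and $K\subseteq G$ with $K_H\subseteq K$, and let $\sigma$ be the real group structure on $G$ with real locus $K$. Then $\mu(gH)=\sigma(g)H$ is an equivariant real structure on $X$. Let $\mathfrak q$ be the orthogonal complement of $\mathrm{Lie}(K_H)$ in $\mathrm{Lie}(K)$ for an invariant scalar product. Mostow's decomposition \cite{Mos55} is the diffeomorphism
\[K\times_{K_H}\mathfrak q\to X(\C),\qquad[g,\xi]\mapsto g\exp(i\xi)H.\]
In these terms $\mu$ is $\xi\mapsto-\xi$. Its real locus is thus $K/K_H$, a deformation retract of $X(\C)$.

The derived group of $K$ is generated by images of homomorphisms from $\SU(2)$. If they all act trivially, then $X$ is homogeneous under a torus, and so is a torus. Otherwise one of them gives a non-trivial action of $S$ on $X$ for which $\mu$ is $(S,\sigma_c)$-equivariant. If this action is not transitive, Th.~\ref{th:main} applies. If it is transitive, then by assumption $(X,\mu)$ is $\SL_2$ or $\PGL_2$ with its compact real structure. In that case we apply Th.~\ref{th:main} to the action by conjugation.

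\ref{cor:simple}: The dimension of a maximal compact subgroup of $G(\C)^\sigma$ is at least the number of positive roots of $G$, which exceeds the rank. Its identity component is therefore not a torus, and receives a non-trivial homomorphism from $\SU(2)$. This gives an action of $S$ on $X$ for which the real structure is $(S,\sigma_c)$-equivariant. The action is non-trivial because $G$ acts with finite kernel.

If it were transitive, $X$ would be an affine homogeneous space of $G$ of dimension at most three. With the notation above, $K$ would act isometrically and with finite kernel on the manifold $K/K_H$, of dimension at most three. This forces $\dim K\leq6$, whereas $\dim K\geq8$. So Th.~\ref{th:main} applies.
\end{proof}

\begin{remark}
A torus of dimension $n$ has finitely many real forms. Indeed, its automorphism group as a variety is $(\C^*)^n\rtimes\GL_n(\Z)$, the group $\GL_n(\Z)$ has finitely many conjugacy classes of involutions, and every real torus has finite first Galois cohomology. The only other affine surfaces homogeneous under a reductive group are the two treated below.
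\end{remark}

\subsection{Symmetric spaces}

\begin{proof}[Proof of Th.~\ref{th:symmetric}]
We may discard the simple factors of $G$ on which $\theta$ is trivial. By the classification of symmetric pairs, if $\dim X\leq3$ then either $G=S$ and $G^\theta$ is a maximal torus, or $G=S\times S$ and $G^\theta$ is the diagonal. In the first case $X$ is the quadric $Y=\{xy=z^2-1\}$ or its quotient by $\iota=-\mathrm{id}$, which is the complement of a conic in $\PP^2$. In the second case $X$ is $\SL_2$ or $\PGL_2$. No symmetric space is a torus, since its fundamental group is finite. The second part of the theorem now follows from the proof of Cor.~\ref{cor:main}\,\ref{cor:homog} and from Th.~\ref{th:main}\,\ref{main:top}.

The surface $Y$ has four real forms by \cite{BBP}. It remains to treat $Y/\iota$. We use the following description, proved in the section on the surfaces $xy=p(z)$ in \cite{BBP} (see also \cite{Lam05}). The group $\Aut(Y)$ is the free product of
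\[\mathcal A=\PGL_2\times\langle\iota\rangle\qquad\text{and}\qquad\mathcal B=\C[x]\rtimes(\C^*\times\{\pm1\}),\]
amalgamated over their intersection. Here $f\in\C[x]$ acts by $(x,z)\mapsto(x,z+xf(x))$, and $(t,\pm1)$ acts by $(x,z)\mapsto(tx,\pm z)$. The intersection $\mathcal A\cap\mathcal B$ consists of the elements of $\mathcal B$ with $f$ constant.

Let $\mathcal T$ be the subtree of the Bass--Serre tree fixed by $\iota$, and let $\mathcal Z$ be the centralizer of $\iota$ in $\Aut(Y)$. The tree $\mathcal T$ contains the base edge. The group $\mathcal A\subseteq\mathcal Z$ is transitive on the edges at its vertex. The edges at the vertex of $\mathcal B$ are indexed by $\C[x]/\C$, on which $\iota$ acts by $f(x)\mapsto f(-x)$. Those in $\mathcal T$ are thus permuted transitively by $\C[x^2]\subseteq\mathcal Z$. Hence $\mathcal Z$ is transitive on the edges of $\mathcal T$.

As $Y$ is simply connected, $\Aut(Y/\iota)=\mathcal Z/\langle\iota\rangle$. Complex conjugation preserves $\mathcal A$ and $\mathcal B$ and fixes $\iota$. So $\Aut(Y/\iota)\rtimes\Gamma$ acts on $\mathcal T$ without inversion. A real structure is an involution in this group and therefore fixes a vertex. Up to equivalence, this vertex is an end of the base edge. Thus the class of the real structure comes from $H^1(\Gamma,\PGL_2)$ or from $H^1(\Gamma,\C[x^2]\rtimes\C^*)$. The first set has two elements. The second is trivial by the additive and multiplicative forms of Hilbert's Theorem~90.

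Hence $Y/\iota$ has at most two real forms. The complements of the two smooth real conics in $\PP^2_\R$ are not isomorphic, since only one of them has compact real locus. So there are exactly two.
\end{proof}

\end{document}
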